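\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath, amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{problem}{Problem}
\numberwithin{equation}{section}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\rank}{rank}
\newcommand{\ip}[2]{\langle #1, #2 \rangle}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\e}{\varepsilon}
\newcommand{\HS}{\mathrm{HS}}

\begin{document}

\title[Covariance matrices of arbitrary distributions]
  {Which distributions need logarithmic oversampling?}
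\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a distribution in a ball of radius $O(\sqrt n)$ in $\R^n$ with bounded covariance,
$O(n \log n)$ independent points suffice to approximate the covariance matrix in the
operator norm. R.~Vershynin asked for a classification of the distributions that need the
logarithm. We find the order of the optimal sample size for each individual distribution.
It is $\kappa n$, where the factor $1 \le \kappa \lesssim \log n$ is read off from the
one-dimensional marginals. We also give matching, dimension-free upper and lower bounds on
the expected error of the sample covariance matrix, for every distribution with finite
second moment and every sample size. Both results come from a formula, exact up to absolute
constants, for the expected norm of any sum of independent centered random matrices of rank
one. The formula covers all matrices with independent centered entries, and it confirms a
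conjecture of R.~Lata{\l}a and W.~\'Swi\k{a}tkowski.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The approximation problem for a given distribution}
Let $X$ be a random vector in $\R^n$ with $\E\|X\|_2^2 < \infty$, and let $X_1,\ldots,X_N$
be its independent copies. We compare the matrices
$$
\Sigma = \E XX^T \quad \text{and} \quad \Sigma_N = \frac1N \sum_{i=1}^N X_i X_i^T
$$
in the operator norm. We call them the covariance and the sample covariance matrices,
although we never need $X$ to have mean zero. Suppose for the moment that
\begin{equation} \label{bounded}
\|X\|_2 \le K\sqrt n \ \text{ a.s.}, \qquad \|\Sigma\| \le 1
\end{equation}
for some $K \ge 1$. A theorem of M.~Rudelson \cite{R} shows that a sample of size
$N = O(n \log n)$ achieves any fixed accuracy. The uniform distribution on an orthogonal
basis does require this many points, while the uniform distribution on the sphere requires
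only $O(n)$. R.~Vershynin \cite[Section~1.4]{V} proposed to classify the distributions for
which the logarithm is needed. We solve this problem in the following quantitative form.

\begin{problem}
Given the distribution of $X$, find the order of the sample size needed to approximate
$\Sigma$ by $\Sigma_N$. More generally, find the order of $\E\|\Sigma_N - \Sigma\|$ for
every $N$.
\end{problem}

\subsection{Earlier results}
Most of the literature gives sufficient conditions for a linear sample size. R.~Adamczak et
al.\ \cite{ALPT} treated sub-exponential distributions. Vershynin \cite{V} conjectured that
it is enough to add to \eqref{bounded} the assumption
\begin{equation} \label{qth moment}
\E |\ip Xx|^q \le L^q \quad \text{for } x \in S^{n-1},
\end{equation}
and he proved this for $q>4$ up to a power of $\log\log n$. After the work in
\cite{SV, MP, GLPT}, the conjecture was established by K.~Tikhomirov \cite{Ti} for all
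$q>2$, with the error $O(\sqrt{n/N})$ if $q>4$. Dimension-free upper bounds under moment
assumptions are proved in \cite{AZ, JMSW}. For Gaussian vectors, V.~Koltchinskii and
K.~Lounici \cite{KL} found matching upper and lower bounds.

For arbitrary distributions, matrix concentration inequalities determine the error up to a
factor that is logarithmic in the dimension, see J.~Tropp \cite{Tr}. The sharper
inequalities of \cite{BBH, BrH} remove this factor when certain auxiliary parameters are
smaller than the main term by a power of $\log n$.

\subsection{The optimal sample size}
For $X$ satisfying \eqref{bounded}, define the {\em oversampling factor} $\kappa(X)$ as the
infimum of the numbers $\kappa \ge 1$ with the following property. For every $p \ge 2$
there is a subspace $E \subseteq \R^n$ of codimension at most $e^p$ such that
\begin{equation} \label{kappa}
\E \Big[ \ip Xx^2 \exp\Big( \frac{p \ip Xx^2}{\kappa n} \Big) \Big] \le 2
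\quad \text{for } x \in E \cap S^{n-1}.
\end{equation}
Only $p < \log n$ matters here, since otherwise one can take $E = \{0\}$.

\begin{theorem} \label{sample size}
Let $X$ satisfy \eqref{bounded}, and let $\kappa = \kappa(X)$.

(i) If $N \ge K^2 \kappa n$, then $\E\|\Sigma_N - \Sigma\| \lesssim K\sqrt{\kappa n/N}$.

(ii) If $N \ge n$ and $\|\Sigma_N - \Sigma\| \le 1$ with probability at least $0.99$, then
$N \gtrsim K^{-4} \kappa n$.
\end{theorem}

\begin{remarks}
1. The symbols $\lesssim$, $\gtrsim$ and $\asymp$ hide only absolute constants. Thus, for
fixed $K$ and fixed accuracy, the least sufficient sample size $N \ge n$ is of order
$\kappa(X) n$.

2. One always has $\kappa(X) \le 1 + 2K^2 \log n$, which recovers Rudelson's bound.

3. Assume \eqref{qth moment} for some $q>2$. Splitting at the level $\ip Xx^2 = n/\log n$,
we bound the left side of \eqref{kappa} for $p < \log n$ by
$e^{1/\kappa} + n^{K^2/\kappa} L^q (n^{-1}\log n)^{q/2-1}$. Hence
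$\kappa(X) \le \max(3, 4K^2/(q-2))$ for $n \ge n_0(q,L)$. So Vershynin's conjecture is a
special case of part (i), with the error $O(\sqrt{n/N})$ for every $q>2$.
\end{remarks}

\subsection{The error for an arbitrary distribution}
We now drop \eqref{bounded}. Throughout, $\e_i$ denote independent random signs, which are
independent of everything else.

\begin{theorem} \label{main}
Let $X$ be any random vector in $\R^n$ with $\E\|X\|_2^2 < \infty$, and let $N \ge 1$. Put
$M = 2\,\E\max_{i \le N}\|X_i\|_2^2$ and $\bar X = X \one_{\{\|X\|_2^2 \le M\}}$, and
define $\bar X_i$ in the same way. Then
\begin{multline*}
\E\|\Sigma_N - \Sigma\| + \frac{\|\Sigma\|}{\sqrt N}
\asymp \frac MN + \frac{1}{\sqrt N} \big\| \E \|\bar X\|_2^2\, \bar X \bar X^T \big\|^{1/2} \\
+ \sup_{p \ge 2} \ \inf_{\codim E \le e^p} \ \sup_{x \in E,\, \|x\|_2 \le 1}
\Big\| \frac1N \sum_{i=1}^N \e_i \ip{\bar X_i}{x}^2 \Big\|_{L_p}.
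\end{multline*}
\end{theorem}

\begin{remarks}
1. The first two terms on the right are the familiar lower bounds, cf.\ \cite{Tr}. The third
describes an effect of the coupon collector type: among $e^p$ unrelated directions, one will
show a deviation of probability $e^{-p}$. The theorem says that there is no other source of
error.

2. The third term can be written through the moments of the marginals. For independent
copies $\xi_i$ of a symmetric random variable $\xi$, Lata{\l}a \cite{La97} proved that
$\|\sum_{i \le N}\xi_i\|_{L_p}$ is equivalent to the maximum of
$(p/s)(N/p)^{1/s}\|\xi\|_{L_s}$ over $\max(2,p/N) \le s \le p$.

3. The term $\|\Sigma\|/\sqrt N$ on the left accounts for degenerate cases such as a
constant $X$. It can be omitted if $\Sigma = I$ and $n \ge 2$, see
Section~\ref{s: covariance}.
\end{remarks}

\subsection{Norms of sums of independent rank-one matrices}
Both theorems follow from a result in which the summands need not be identically
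distributed or positive semidefinite. A random matrix $Z$ is called {\em symmetric} if $Z$
and $-Z$ have the same distribution; matrices with $A = A^T$ are called self-adjoint. For a
random $n \times n$ matrix $S$ and a subspace $E$ we define the {\em weak moments}
$$
w_p(S,E) = \sup_{\substack{u,v \in E \\ \|u\|_2, \|v\|_2 \le 1}} \|\ip{Su}{v}\|_{L_p},
\qquad w(S) = \sup_{p \ge 2}\ \inf_{\codim E \le e^p} w_p(S,E).
$$

\begin{theorem} \label{rank one}
Let $Z_1,\ldots,Z_N$ be independent symmetric integrable random $n \times n$ matrices of
rank at most one. Put
\begin{equation} \label{S V}
S = \sum_{i} Z_i, \qquad V = \Big\| \sum_i \big( Z_i Z_i^T + Z_i^T Z_i \big) \Big\|^{1/2}.
\end{equation}

(i) Let $M = 2\,\E\max_i\|Z_i\|$ and $\bar S = \sum_i Z_i \one_{\{\|Z_i\| \le M\}}$. Then
$$
\E\|S\| \asymp \E V + w(\bar S).
$$

(ii) For every $p \ge 2 + \log n$,
$$
(\E\|S\|^p)^{1/p} \asymp \|V\|_{L_p} + w_p(S,\R^n).
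$$
\end{theorem}

Summands with mean zero are reduced to symmetric ones by multiplying them by random signs,
and rectangular matrices can be padded with zeros. The noncommutative Khintchine
inequality, on which \cite{R} is based, gives $\E\|S\| \lesssim \sqrt{\log(2n)}\; \E V$.
Theorem~\ref{rank one} replaces the logarithmic factor by an additive term, and this term
is necessary. Here is one consequence.

\begin{corollary} \label{columns}
Let $A$ be an $n \times N$ matrix whose columns $X_i$ are arbitrary independent random
vectors. Then, for $p \ge 4 + 2\log n$,
$$
(\E\|A\|^p)^{1/p} \asymp \big( \E\max_i \|X_i\|_2^p \big)^{1/p}
+ \sup_{x \in S^{n-1}} \big( \E\|A^T x\|_2^p \big)^{1/p}.
$$
\end{corollary}

A matrix with independent entries is also a sum of independent rank-one matrices, and for
it $V$ is equivalent to the largest Euclidean norm of a row or a column. So
Theorem~\ref{rank one} determines the expected norm of every matrix with independent
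centered entries. Two-sided bounds were known for identically distributed entries
\cite{Se} and for Gaussian entries \cite{BH, LHY}. For random signs with arbitrary weights,
restricting $E$ to coordinate subspaces gives
\begin{multline*}
\E\|(a_{ij}\e_{ij})\| \lesssim \max_i \|(a_{ij})_j\|_2 + \max_j \|(a_{ij})_i\|_2 \\
+ \max_{2 \le k \le n}\ \min_{|I| \le k}\ \sup_{u,v \in S^{n-1}}
\Big\| \sum_{i,j \notin I} a_{ij}\e_{ij} u_i v_j \Big\|_{L_{1+\log k}}.
\end{multline*}
Lata{\l}a and \'Swi\k{a}tkowski \cite{LS} proved the reverse inequality and conjectured this
one. Lata{\l}a \cite{La24} proved it for weights in $\{0,1\}$, and up to a factor
$\log\log\log n$ in general.

\subsection{Organization of the paper}
Section~\ref{s: outline} explains the method and collects standard tools.
Section~\ref{s: perturbation} contains a deterministic perturbation estimate. It is used in
Section~\ref{s: moments} to bound the moments of $S$, which is the main step.
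Section~\ref{s: dimension free} removes the dependence on the dimension and proves the
matching lower bound. Theorems~\ref{sample size} and~\ref{main} are deduced in
Section~\ref{s: covariance}.

\section{Outline of the method and preliminaries} \label{s: outline}

\subsection{Local moments}
Consider the model case $S = \sum_i \e_i \gamma_i u_i u_i^T$, where $u_i$ are unit vectors
and $\sum_i \gamma_i^2 u_i u_i^T \preceq I$. Changing one sign at a time leads,
heuristically, to
$$
\E \tr S^p \approx \E \sum_i \gamma_i^2 \sum_{a+b=p-2} \ip{S^a u_i}{u_i} \ip{S^b u_i}{u_i}.
$$
If each of the $p-1$ products is bounded by $\ip{S^{p-2}u_i}{u_i}$, one obtains the
noncommutative Khintchine inequality, with its factor $\sqrt p \approx \sqrt{\log n}$.
Nothing would be lost if the {\em local moments} $\ip{S^b u_i}{u_i}$ behaved like the even
moments $b^{-3/2}\Lambda^b$ of a semicircle law, because this sequence is comparable to its
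convolution with itself.

We therefore let $\Lambda_i$ be the smallest number for which the local moments of $u_i$ of
orders $m = 2,4,8,\ldots,p$ are at most $m^{-3/2}\Lambda_i^m$. We then estimate
$\E\sum_i \gamma_i^2\Lambda_i^p$ together with $\E\tr S^p$. The effect of one summand on a
local moment of order $m$ is governed by local moments of order at most $2m$, and the trace
is governed by those of order at most $p$. This gives a closed system of inequalities.

Two observations make the system solvable. First, the second order effect of the $i$-th
summand on the $j$-th local moment has a bound that is symmetric in $i$ and $j$. So it can
be charged to the larger of $\Lambda_i$ and $\Lambda_j$. Second, the first order effects
matter only at the orders $m$ where the definition of $\Lambda_j$ is nearly tight. There the
gradient of the local moment is controlled in the nuclear norm, and the weak moments of $S$
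apply.

Changing one summand at a time is the method of exchangeable pairs, which was applied to
concentration by S.~Chatterjee \cite{Ch} and to matrices in \cite{MJCFT}.

\subsection{Removing the dimension}
To pass from $p \approx \log n$ to the quantity $w(S)$, we cut the space into blocks whose
dimensions grow doubly exponentially. This idea comes from the work of R.~Lata{\l}a,
R.~van Handel and P.~Youssef \cite{LHY}, where the blocks are sets of coordinates. We have
no preferred basis, so we build the blocks from eigenvectors of suitable variance matrices.
The blocks near the diagonal are handled by the moment bound, and the rest by a second
moment computation.

\subsection{Notation and preliminaries}
The letters $C, c, C_0, C_1, \ldots$ denote positive absolute constants, and logarithms are
natural. The operator, Hilbert--Schmidt and nuclear norms are $\|\cdot\|$,
$\|\cdot\|_{\HS}$ and $\|\cdot\|_*$. The positive semidefinite order is $\preceq$, and all
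projections are orthogonal.

We freely use symmetrization, the contraction principle, and the inequalities of L\'evy and
Khintchine--Kahane, see \cite{LT}. We also need the following form of
Hoffmann-J{\o}rgensen's inequality.

\begin{lemma}[{\cite[Proposition~6.8]{LT}}] \label{HJ}
Let $Y_i$ be independent symmetric random vectors in a normed space, and let $p \ge 1$. If
$\P\{\|\sum_i Y_i\| > t\} \le 24^{-p}$, then
$$
\Big( \E\Big\|\sum_i Y_i\Big\|^p \Big)^{1/p} \le 6t + 6\big(\E\max_i\|Y_i\|^p\big)^{1/p}.
$$
\end{lemma}

For every real random variable $Y$, every $\theta>0$ and $p \ge 1$, we have
\begin{equation} \label{mgf}
\|Y\|_{L_p} \le \theta^{-1}\big( p + \log \E e^{\theta|Y|} \big).
\end{equation}
This follows by applying $x_+^p \le p^p e^x$ to $x = \theta|Y| - \log\E e^{\theta|Y|}$. For
sums of bounded variables there is a well known converse.

\begin{lemma} \label{scalar}
Let $Y$ be a sum of independent symmetric real random variables, each bounded by $R$ in
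absolute value. If $\|Y\|_{L_p} \le R$ for some $p \ge 2$, then
$$
\E\exp\Big( \frac{p|Y|}{10R} \Big) \le e^p, \qquad
\|Y\|_{L_{p'}} \le \frac{20p'}{p} R \quad \text{for } p' \ge p.
$$
\end{lemma}

\begin{proof}
Start summing at any index. By the inequalities of L\'evy and Markov, the partial sums leave
$[-4R,4R]$ with probability at most $2 \cdot 4^{-p} \le e^{-p}$. When they first leave it,
they are still in $[-5R,5R]$. Restarting at each exit time gives
$\P\{|Y| > 5jR\} \le e^{-jp}$ for integers $j \ge 0$. So the exponential moment is at most
$\sum_{j \ge 0} e^{(j+1)p/2 - jp} \le e^p$. The second claim follows from \eqref{mgf}.
\end{proof}

\section{Perturbation of local moments} \label{s: perturbation}

Nothing is random in this section, and all projections in it have rank at most two. Put
$\omega_a = (a+1)^{-3/4}$ for integers $a \ge 0$. Splitting each sum at $a = s/2$, one checks
that for some $C_0 \ge 1$ and all $s \ge 0$,
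\begin{equation} \label{convolution}
\sum_{a+b=s}\omega_a^2\omega_b^2 \le C_0\omega_s^2, \quad
\sum_{a+b=s}\omega_a^2\omega_b \le C_0\omega_s, \quad
\sum_{a+b=s}\omega_a\omega_b \le \frac{C_0}{\sqrt{s+1}}.
\end{equation}

Call a self-adjoint matrix $Z$ {\em admissible} if it has rank at most two, $\|Z\| \le 1$,
and $Z^2 = \|Z\|^2 P_Z$, where $P_Z$ is the projection onto its range. Call a projection $P$
{\em $(L,\Lambda,d)$-thin} for a self-adjoint matrix $A$ if
$$
\tr(P|A|^b) \le L\,\omega_b^2\,\Lambda^b \quad \text{for } b = 0,1,\ldots,d.
$$
If both $P$ and $P'$ have this property, then
\begin{equation} \label{thin pair}
\|PA^bP'\|_{\HS} \le \big\|P|A|^{b/2}\big\|_{\HS} \big\||A|^{b/2}P'\big\|_{\HS}
\le L\omega_b^2\Lambda^b \quad \text{for } b \le d.
\end{equation}

Fix a projection $P$ and an even integer $m \ge 2$. We study the local moment
\begin{equation} \label{y}
y(A) = m^{3/2}\tr(PA^m) \ge 0.
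\end{equation}
Its gradient is $\nabla y(A) = m^{3/2}\sum_{a+b=m-1}A^aPA^b$, and we write
$y'(A)[Z] = \tr(\nabla y(A) Z)$. Second order effects will be measured by
$$
q(Z,P;A,\Lambda) = \sqrt m\, \sum_{a=0}^{m-2} \frac{\omega_{m-2-a}}{\omega_a}
\cdot \frac{\|ZA^aP\|_{\HS}^2}{\Lambda^{2a+2}}.
$$
Note that $q$ is non-increasing in $\Lambda$.

\begin{lemma}[Summation] \label{summation}
Let $P$ be $(L,\Lambda,2m)$-thin for $A$, and let $Z_i$ be self-adjoint matrices with
$\sum_i Z_i^2 \preceq I$. Then
$$
\|\nabla y(A)\|_* \le CLm\Lambda^{m-1}, \qquad \sum_i q(Z_i,P;A,\Lambda) \le CL\Lambda^{-2}.
$$
\end{lemma}

\begin{proof}
For $a \le m$ we have $\|A^aP\|_{\HS}^2 = \tr(PA^{2a}) \le L\omega_a^2\Lambda^{2a}$. Moreover,
$\|A^aPA^b\|_* \le \|A^aP\|_{\HS}\|A^bP\|_{\HS}$ and
$\sum_i\|Z_iA^aP\|_{\HS}^2 \le \|A^aP\|_{\HS}^2$. Both claims now follow from the third
inequality in \eqref{convolution}.
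\end{proof}

\begin{proposition}[Perturbation] \label{perturbation}
Let $d \ge m$ be even, $L \ge 1$ and $\Lambda \ge 12C_0L$. Let $Z, Z'$ be admissible, and
suppose that $P$, $P_Z$ and $P_{Z'}$ are $(L,\Lambda,d)$-thin for $A$. Write
$q = q(Z,P;A,\Lambda)$, $q' = q(Z',P;A,\Lambda)$ and $A_t = A + tZ$, where $|t| \le 2$. Then
the following hold.

(a) $|y(A_t) - y(A)| \le CL^2\Lambda^{m-1}$, and $P$, $P_Z$ are $(CL,\Lambda,d)$-thin for
$A_t$.

(b) $q(Z,P;A_t,\Lambda) \le Cq$.

(c) $|y'(A_t)[Z'] - y'(A)[Z']| \le CL^2 m\Lambda^m (q+q')$.

(d) $y'(A)[Z]^2 \le CLm\Lambda^m q\, y(A)$.
\end{proposition}

\begin{proof}
Put $\delta = 1/\Lambda$ and divide $A,Z,Z'$ by $\Lambda$. By homogeneity we may then work
with $\Lambda=1$ and $\|Z\|,\|Z'\| \le \delta \le 1/(12C_0L)$.

\smallskip
{\bf Step 1: generating functions.}
For a formal series $B = \sum_a B_ax^a$ with matrix or scalar coefficients, we write
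$B \ll \sum_a f_ax^a$ if $\|B_a\|_{\HS} \le f_a$ for all $a \le d$. This relation is
preserved by sums and products. Let
$$
G = \sum_a A^ax^a, \qquad G_t = \sum_a A_t^ax^a, \qquad \Omega = \sum_a\omega_a^2x^a.
$$
Let $h$ and $h'$ be the series with coefficients $h_a = \|ZA^aP\|_{\HS}$ and
$h_a' = \|Z'A^aP\|_{\HS}$. We have $1 \ll \Omega$, $x\Omega \ll 3\Omega$ and
$\Omega^2 \ll C_0\Omega$. By \eqref{thin pair}, $h \ll \delta L\Omega$ and
$txZGP_Z \ll 6\delta L\Omega$.

The identity $G_t = G + txGZG_t$ yields
\begin{equation} \label{ZGt}
ZG_tP = \sum_{r \ge 0}(txZGP_Z)^r\, ZGP \ll 2\Omega h.
\end{equation}
Put $\Delta = (G_t-G)P = txGP_Z \cdot ZG_tP$. Then \eqref{thin pair} and \eqref{ZGt} give
\begin{equation} \label{Delta}
P\Delta \ll CLx\Omega h, \qquad P_{Z'}\Delta \ll CLx\Omega h.
\end{equation}
Finally, $2h_ah_c' \le h_a^2\omega_c/\omega_a + (h_c')^2\omega_a/\omega_c$, so the second
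inequality in \eqref{convolution} implies
\begin{equation} \label{triple}
\sum_{a+b+c=m-2} h_a\,\omega_b^2\,h_c' \le Cm^{-1/2}(q+q').
\end{equation}

\smallskip
{\bf Step 2: parts (a) and (b).}
By \eqref{Delta}, $P\Delta \ll C\delta L^2\Omega$. Since $P$ has rank at most two,
$|\tr P(A_t^b - A^b)| \le C\delta L^2\omega_b^2$ for $b \le d$. For $b=m$ this is the first
claim of (a). It also gives the thinness inequalities for $P$ with even $b$, and those with
odd $b$ follow by the Cauchy--Schwarz inequality. Taking $P_Z$ in place of $P$ completes (a).

By \eqref{ZGt}, the Cauchy--Schwarz inequality and \eqref{convolution},
$$
\|ZA_t^aP\|_{\HS}^2 \le 4\Big( \sum_{b+c=a}\omega_b^2h_c \Big)^2
\le 4C_0\,\omega_a\sum_{b+c=a}\omega_b^2\,\frac{h_c^2}{\omega_c}.
$$
Multiply by $\omega_{m-2-a}/\omega_a$ and sum over $a \le m-2$. As
$\s_b$-summation gives $\sum_b\omega_b^2\,\omega_{m-2-c-b} \le C_0\,\omega_{m-2-c}$, we obtain (b).

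\smallskip
{\bf Step 3: parts (c) and (d).}
The number $m^{-3/2}y'(A_t)[Z']$ is the coefficient of $x^{m-1}$ in
$\tr\big((G_tP)^TZ'G_tP\big)$. Subtracting the same series for $t=0$ leaves
$$
2\tr\big((Z'GP)^TP_{Z'}\Delta\big) + \tr\big((P_{Z'}\Delta)^TZ'P_{Z'}\Delta\big)
\ll CL^2x\Omega\,(hh'+h^2).
$$
Now (c) follows from \eqref{triple}, used also with $Z'=Z$.

For (d), note that $y(A_t) = m^{3/2}\|A_t^{m/2}P\|_{\HS}^2$. The derivative of $A_t^{m/2}P$
at $t=0$ is $B = \sum_{a<m/2}A^{m/2-1-a}ZA^aP$. Therefore
$y'(A)[Z]^2 \le 4m^{3/2}y(A)\|B\|_{\HS}^2$. By \eqref{thin pair} and \eqref{triple},
$$
\|B\|_{\HS}^2 = \sum_{a,c<m/2}\tr\big((ZA^aP)^T\,P_ZA^{m-2-a-c}P_Z\,ZA^cP\big)
\le CLm^{-1/2}q.
$$
This proves (d).
\end{proof}

\section{Moments of sums of independent matrices} \label{s: moments}

\begin{proposition} \label{trace}
Let $p \ge 4$ be a power of two. Let $Z_1,\ldots,Z_N$ be independent symmetric random
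$n \times n$ matrices that are almost surely admissible. Suppose that $S = \sum_iZ_i$
satisfies
\begin{equation} \label{weak hypothesis}
\E\exp\tr(WS) \le e^p \quad \text{for every fixed matrix $W$ with } \|W\|_* \le p.
\end{equation}
Then, for the event $\EE = \{\sum_iZ_i^2 \preceq I\}$, one has
$\E(\one_\EE\tr S^p) \le nC^p$.
\end{proposition}

\begin{proof}
We may assume that
\begin{equation} \label{lazy}
\P\{Z_i=0\} \ge 1/2 \quad \text{for all } i.
\end{equation}
Indeed, toss a fair coin for each summand to split $S$ into two sums. Each of them satisfies
\eqref{lazy} and, by Jensen's inequality, \eqref{weak hypothesis}. The corresponding events
contain $\EE$. So it suffices to treat the two sums and apply the triangle inequality.

We write $\E_\EE Y = \E(\one_\EE Y)$. Let $\lambda$ be a large absolute constant. None of the
other constants in this proof depends on $\lambda$.

\smallskip
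{\bf Step 1: the system of inequalities.}
Let $\gamma_j = \|Z_j\|$ and $P_j = P_{Z_j}$. Below, $m$ ranges over $2,4,8,\ldots,p$, and
$k$ always stands for $p/m$. Let $y_{j,m}$ be the function \eqref{y} with $P=P_j$, and put
$$
\Lambda_j = \max\Big( \lambda,\ \max_m y_{j,m}(S)^{1/m} \Big).
$$
H\"older's inequality between consecutive exponents in the list $0,2,4,8,\ldots,p$ shows that
\begin{equation} \label{Pj thin}
P_j \text{ is $(6,\Lambda_j,p)$-thin for } S.
\end{equation}
Define
$$
\Phi_m = \sum_j\gamma_j^2\,y_{j,m}(S)^k \ \ (m<p), \qquad
\Phi_p = p^{3/2}\tr S^p, \qquad \Psi = \sum_j\gamma_j^2\Lambda_j^p.
$$
On $\EE$ we have $\sum_j\gamma_j^2 \le n$ and $\sum_j\gamma_j^2y_{j,p}(S) \le \Phi_p$. Hence
$\Psi \le n\lambda^p + \sum_m\Phi_m$ on $\EE$. We are going to prove that for every $m$,
\begin{equation} \label{system}
\E_\EE\Phi_m \le \frac C\lambda\big( \E_\EE\Phi_m + k2^{-k}\,\E_\EE\Psi \big).
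\end{equation}
All these expectations are finite. Summing \eqref{system} over $m$ and taking $\lambda$ large
enough then gives $\sum_m\E_\EE\Phi_m \le n\lambda^p$, which implies the proposition.

\smallskip
{\bf Step 2: the trace.}
We begin with $m=p$. Fix $i$, and let $S_t = S+(t-1)Z_i$ and $\phi(t) = \tr S_t^p$. By
\eqref{Pj thin} and Proposition~\ref{perturbation}(a), $P_i$ is $(C,\Lambda_i,p)$-thin for
$S_t$ when $|t| \le 1$. So \eqref{thin pair} and \eqref{convolution} give
$$
|\phi''(t)| = p\,\Big|\sum_{a+b=p-2}\tr(Z_iS_t^aZ_iS_t^b)\Big|
\le Cp^{-1/2}\gamma_i^2\Lambda_i^{p-2}.
$$
Changing the sign of $Z_i$ preserves the joint distribution and the event $\EE$. Therefore
$\E_\EE\phi'(1) = \frac12\E_\EE(\phi'(1)-\phi'(-1))$. The sum over $i$ of the derivatives
$\phi'(1)$ equals $p\tr S^p$. It follows that $\E_\EE\Phi_p \le C\lambda^{-2}\E_\EE\Psi$, as
required.

\smallskip
{\bf Step 3: changing a sign in a local moment.}
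For the rest of the proof, fix $m<p$, so that $k \ge 2$. Put
$$
\Lambda_{ij} = \max(\Lambda_i,\Lambda_j), \qquad r_{ij} = p\,q(Z_i,P_j;S,\Lambda_{ij}).
$$
By Lemma~\ref{summation} and the monotonicity of $q$,
\begin{equation} \label{sum r}
\sum_i r_{ij} \le Cp/\lambda^2 \quad \text{on } \EE, \text{ for every } j.
\end{equation}
When $j$ is fixed we write $y = y_{j,m}$ and
$$
W(A) = \frac{k\nabla y(A)}{y(A)}, \qquad b_{ij} = \tr(W(S)Z_i), \qquad
\psi(b) = \min(|b|,b^2).
$$
If $y(A)=0$, then $\nabla y(A)=0$, and we set $W(A)=0$.

Since $y$ is homogeneous of degree $m$,
\begin{equation} \label{Euler}
p\,y(S)^k = \sum_i k\,y(S)^{k-1}y'(S)[Z_i].
\end{equation}
Fix $i$, and let $f(t) = y(S+(t-1)Z_i)$ and
$$
D = kf(1)^{k-1}f'(1) - kf(-1)^{k-1}f'(-1).
$$
Changing the sign of $Z_i$ replaces $f(t)$ by $f(-t)$. It preserves $D$, $\EE$, $\gamma_j$
and $P_j$, also when $i=j$. Hence
\begin{equation} \label{flip}
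\E_\EE\big[\gamma_j^2\,kf(1)^{k-1}f'(1)\big] = \tfrac12\E_\EE[\gamma_j^2D]
\le \E_\EE\big[\gamma_j^2|D|\one_{\{f(1) \ge f(-1)\}}\big].
\end{equation}
Proposition~\ref{perturbation}(c) gives $k|f'(t)-f'(1)| \le Q$ for $|t| \le 1$, where
$Q = C\Lambda_{ij}^mr_{ij}$. Suppose that $f(1) \ge f(-1)$. If $f(1)=0$, then $D=0$. Otherwise
$$
0 \le f(1)^{k-1}-f(-1)^{k-1} \le f(1)^{k-1}\min\big(1,\ 2|b_{ij}|+2Q/f(1)\big).
$$
Using $|b|\min(1,2|b|+2s) \le 4\psi(b)+s$ for $s \ge 0$, we get
$|D| \le 4f(1)^k\psi(b_{ij}) + 2f(1)^{k-1}Q$. With \eqref{Euler} and \eqref{flip}, this yields
\begin{equation} \label{Tij}
p\,\E_\EE\Phi_m \le C\,\E_\EE\sum_{i,j}\gamma_j^2T_{ij},
\end{equation}
where
$$
T_{ij} = y_{j,m}(S)^k\,\psi(b_{ij}) + y_{j,m}(S)^{k-1}\Lambda_{ij}^m\,r_{ij}.
$$
We call the pair $(i,j)$ {\em regular} if $\Lambda_{ij}^m \le 2y_{j,m}(S)$.

\smallskip
{\bf Step 4: irregular pairs.}
By Proposition~\ref{perturbation}(d),
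$y(S)^kb_{ij}^2 \le Ck\,y(S)^{k-1}\Lambda_{ij}^mr_{ij}$. So an irregular pair has
$T_{ij} \le Ck2^{-k}\Lambda_{ij}^pr_{ij}$. Now
$$
\gamma_j^2\|Z_iS^aP_j\|_{\HS}^2 = \gamma_i^2\gamma_j^2\|P_iS^aP_j\|_{\HS}^2,
$$
and thus $\gamma_j^2\Lambda_{ij}^pr_{ij}$ does not change when $i$ and $j$ are interchanged.
At the cost of a factor $2$, we may sum it only over the pairs with
$\Lambda_i \le \Lambda_j$. By \eqref{sum r}, on $\EE$ we obtain
\begin{equation} \label{irregular}
\sum_{(i,j)\text{ irregular}}\gamma_j^2T_{ij}
\le Ck2^{-k}\sum_j\gamma_j^2\Lambda_j^p\sum_ir_{ij}
\le \frac{Cp}{\lambda^2}\,k2^{-k}\,\Psi.
\end{equation}

\smallskip
{\bf Step 5: regular pairs, removal of a summand.}
Fix $j$, and put $\rho(B) = y(B)^{1/m}$ for self-adjoint $B$. Call $B$ {\em tame} if
$\rho(B) \ge \lambda/2$ and $P_j$ is $(C_1,\rho(B),2m)$-thin for $B$. The constant $C_1$ is
chosen below. By Lemma~\ref{summation},
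\begin{equation} \label{W tame}
\|W(B)\|_* \le Cp/\lambda \quad \text{for tame } B.
\end{equation}

Suppose that $(i,j)$ is regular, and let $A = S-Z_i$. Apply
Proposition~\ref{perturbation}(a) to the matrix $S$ with $\Lambda = \Lambda_{ij}$. It gives
$|y(A)-y(S)| \le Cy(S)/\lambda$. So, for large $\lambda$,
\begin{equation} \label{one percent}
|y(A)-y(S)| \le 0.01\,y(S), \qquad
\Lambda_{ij}^{2m} \le 5\min(\rho(A),\rho(S))^{2m}.
\end{equation}
It also shows that $P_i$ and $P_j$ are $(C,\Lambda_{ij},p)$-thin for both $A$ and $S$. In view
of \eqref{one percent}, we can choose $C_1$ so that $P_i$ and $P_j$ are
$(C_1,\rho(B),2m)$-thin for $B$ when $B=A$ or $B=S$. In particular, $A$ and $S$ are tame.
Moreover, \eqref{one percent} and part (b) of the same proposition give
\begin{equation} \label{q removed}
p\,q(Z_i,P_j;A,\rho(A)) \le 5p\,q(Z_i,P_j;A,\Lambda_{ij}) \le Cr_{ij}.
\end{equation}

Now let $i \ne j$, and condition on all summands except $Z_i$. This fixes $A$ and the
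function $y$. We regard $b_{ij}$, $r_{ij}$ and $y(S)^k$ as functions $b(z)$, $r(z)$ and $F(z)$
of the value $z$ of $Z_i$, and we put $\beta(z) = \tr(W(A)z)$. Call $z$ regular if, when
$Z_i=z$, the event $\EE$ holds and $(i,j)$ is regular. For two regular values $z,z'$, we apply
Proposition~\ref{perturbation}(c) to $A$ with $\Lambda = \rho(A)$ and $d=2m$. By
\eqref{q removed},
\begin{equation} \label{mixed}
\Big| \frac{k\,y'(A+tz)[z']}{y(A)} - \beta(z') \Big| \le C_2\big(r(z)+r(z')\big)
\quad \text{for } 0 \le t \le 1.
\end{equation}
Let $\BB$ be the set of regular $z$ with $|\beta(z)| > 100C_2r(z)$. By \eqref{mixed} and
\eqref{one percent},
\begin{equation} \label{not B}
\psi(b(z)) \le |b(z)| \le Cr(z) \quad \text{for regular } z \notin \BB.
\end{equation}
For $z,z' \in \BB$, the right side of \eqref{mixed} is at most
$(|\beta(z)|+|\beta(z')|)/100$. Take $z'=z$, first setting $t=1$ and then integrating over
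$t$. This gives
\begin{equation} \label{on B}
|b(z)| \le 2|\beta(z)|, \qquad
F(z) \le F(0)\Big(1+\frac{2|\beta(z)|}{k}\Big)^k \le F(0)e^{2|\beta(z)|}.
\end{equation}
For general $z,z' \in \BB$, setting $t=1$ gives
\begin{equation} \label{exchange}
|\beta(z')| \le 2\,|\tr(W(A+z)z')| + |\beta(z)|/50.
\end{equation}

\smallskip
{\bf Step 6: regular pairs, use of the weak moments.}
For a fixed matrix $B$, let
$$
\ell_i(B) = \log\E\cosh\big(8\tr(W(B)Z_i')\big) \ge 0,
$$
where the expectation is over an independent copy $(Z_i')$ of the sequence $(Z_i)$. If $B$ is
tame, then \eqref{W tame}, \eqref{weak hypothesis} and Jensen's inequality imply
\begin{equation} \label{sum ell}
\sum_i\ell_i(B) = \log\E\exp\Big(8\tr\Big(W(B)\sum_iZ_i'\Big)\Big)
\le 8\|W(B)\|_* \le \frac{Cp}{\lambda}.
\end{equation}
Keep the conditioning of Step~5, and let $\E_z$ denote the expectation over $z=Z_i$. We claim
that
\begin{equation} \label{claim}
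\E_z\big[F(z)\psi(b(z))\one_\BB\big]
\le C\,\E_z\big[F(z)\,\ell_i(A+z)\,\one_\EE\one_{\{A+z\text{ tame}\}}\big].
\end{equation}
We may assume that $\BB$ is nonempty. Then $A$ is tame, and $\EE$ holds when $z=0$. So, by
\eqref{lazy}, the expectation on the right of \eqref{claim} is at least
$\frac12F(0)\ell_i(A)$. Put
$$
\BB_1 = \{z \in \BB : |\beta(z)|>4\}, \qquad
H = \log\big(1+\E_ze^{4|\beta(z)|}\one_{\BB_1}\big).
$$
Since $\cosh 8x \ge 1+e^{4x}$ for $x \ge 4$, we have $H \le \ell_i(A)$. We split $\BB$ into
three parts and use \eqref{on B} on each.

The values with $|\beta(z)| \le 4$ contribute at most
$CF(0)\,\E_z\beta^2\one_{\{|\beta| \le 4\}}$ to the left side of \eqref{claim}. This is at most
$CF(0)\ell_i(A)$, because $\ell_i(A) \ge \log(1+\E_z\beta^2\one_{\{|\beta| \le 4\}})$ and the
last expectation does not exceed $16$.

For the values with $|\beta(z)| > \max(4,H)$ we have
$$
F(z)\psi(b(z)) \le F(0)e^{3|\beta(z)|} \le F(0)e^{4|\beta(z)|-H}.
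$$
They contribute at most $F(0)(1-e^{-H}) \le F(0)\ell_i(A)$.

Finally, let $z \in \BB$ satisfy $4<|\beta(z)| \le H$. By \eqref{exchange},
$$
e^{\ell_i(A+z)} \ge \tfrac12\,\E_{z'}e^{4|\beta(z')|-0.08H}\one_{\BB_1}(z')
= \tfrac12(e^H-1)e^{-0.08H} \ge e^{H/2}.
$$
Thus $\psi(b(z)) \le 2H \le 4\ell_i(A+z)$. For such $z$ the event $\EE$ holds and $A+z$ is
tame, so \eqref{claim} is proved.

It remains to add up. A regular pair has $T_{ij} \le y(S)^k(\psi(b_{ij})+2r_{ij})$. If $(j,j)$
is regular, then $\psi(b_{jj}) \le \|W(S)\|_* \le Cp/\lambda$ by \eqref{W tame}. For $i \ne j$
we use \eqref{not B} and \eqref{claim}, multiply by $\gamma_j^2$, and remove the conditioning.
Summing over $i$ with the help of \eqref{sum r} and \eqref{sum ell}, and then over $j$, we
arrive at
$$
\E_\EE\sum_{(i,j)\text{ regular}}\gamma_j^2T_{ij} \le \frac{Cp}{\lambda}\,\E_\EE\Phi_m.
$$
Together with \eqref{Tij} and \eqref{irregular}, this proves \eqref{system}, and with it the
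proposition.
\end{proof}

We now return to matrices of rank one.

\begin{corollary} \label{restricted}
Let $S$ and $V$ be as in Theorem~\ref{rank one}. If $p \ge 2$, $s>0$ and
$w_p(S,\R^n) \le s$, then
$$
\E\big(\|S\|^p\one_{\{V \le s\}}\big) \le n(Cs)^p.
$$
\end{corollary}

\begin{proof}
Replace $Z_i$ by $Z_i\one_{\{\|Z_i\| \le s\}}$. This does not change $S$ on $\{V \le s\}$, and
it does not increase $V$ or the weak moments. The $2n \times 2n$ matrices
$\hat Z_i = \left(\begin{smallmatrix}0 & Z_i\\ Z_i^T & 0\end{smallmatrix}\right)$ are
admissible after division by any number that is at least $s$. Their sum $\hat S$ satisfies
$\|\hat S\| = \|S\|$, and $\|\sum_i\hat Z_i^2\| \le V^2$. Also,
$\|\ip{\hat Sx}{x}\|_{L_p} \le s$ for all unit vectors $x$.

Choose a power of two $p' \in [p,2p]$ with $p' \ge 4$. Applying Lemma~\ref{scalar} twice gives
$\E\exp(p'|\ip{\hat Sx}{x}|/400s) \le e^{p'}$. A self-adjoint matrix of nuclear norm at most
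one is a convex combination of the matrices $\pm xx^T$. So, by convexity, $\hat S/400s$
satisfies \eqref{weak hypothesis} with $p'$ in place of $p$. Proposition~\ref{trace} and
H\"older's inequality finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{rank one}(ii)]
Let $s = 50\|V\|_{L_p}+w_p(S,\R^n)$, which we may assume to be finite and positive. Since
$n \le e^p$, Corollary~\ref{restricted} and Markov's inequality give
$\P\{\|S\|>Cs\} \le 2 \cdot 50^{-p} \le 24^{-p}$. As $\max_i\|Z_i\| \le V$, the upper bound
follows from Lemma~\ref{HJ}. For the lower bound, the weak moments are clearly at most
$(\E\|S\|^p)^{1/p}$. Moreover, $S$ has the same distribution as $\sum_i\e_iZ_i$, and Jensen's
inequality gives
\begin{equation} \label{V lower}
V^2 \le 2\,\E_\e\Big\|\sum_i\e_iZ_i\Big\|^2.
\end{equation}
Hence $\|V\|_{L_p} \le \sqrt2\,(\E\|S\|^p)^{1/p}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{columns}]
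Denote the left side by $t$ and the two terms on the right by $a$ and $b$. Clearly
$\max(a,b) \le t \le \sqrt N a$, so we may assume that all three are finite. Apply
Theorem~\ref{rank one}(ii) with exponent $p/2$ to $Z_i = \e_iX_iX_i^T$. Here
$V \le \sqrt2\,\|A\|\max_i\|X_i\|_2$ and $w_{p/2}(S,\R^n) \le b^2$. Since
$\|\E AA^T\| \le b^2$, symmetrization yields $t^2 \lesssim b^2+at$. Thus $t \lesssim a+b$.
\end{proof}

\section{Dimension-free estimates} \label{s: dimension free}

The next theorem is the bounded case of Theorem~\ref{rank one}(i).

\begin{theorem} \label{bounded sums}
Let $S$ and $V$ be as in Theorem~\ref{rank one}, and suppose that $\|Z_i\| \le M$ almost
surely for some number $M$ and all $i$. Then
$$
M+\E\|S\| \asymp M+\|V\|_{L_2}+w(S).
$$
\end{theorem}

In both halves of the proof we will rescale so that $M \le 1/2$ and $\E V^2 \le 1/2$. We may
assume that $Z_i = \e_iX_iY_i^T$, where the pairs $(X_i,Y_i)$ are independent and
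$\|X_i\|_2 = \|Y_i\|_2$. Put
$$
\Theta_i = X_iX_i^T+Y_iY_i^T, \qquad U = \sum_i\tr(\Theta_i)\,\Theta_i.
$$
Then $\tr\Theta_i \le 1$ and $\|U\| = 2V^2$, so $\E\|U\| \le 1$. For a projection $P$, now of
any rank, define $D(P) = \sum_i\E\tr(P\Theta_i)\,\Theta_i$. We have
\begin{equation} \label{D}
0 \preceq D(P) \preceq I, \qquad \tr D(P) = \tr(P\,\E U) \le \rank P.
\end{equation}

\begin{proof}[Proof of the upper bound on $\E\|S\|$]
We rescale so that in addition $w(S)<1$, and we show that $\E\|S\| \le C$.

\smallskip
{\bf Step 1: construction of the blocks.}
Let $d_l = \exp(10^l)$. For each $l \ge 1$ choose a subspace $E_l$ such that
$$
\codim E_l \le d_l^{1/2}, \qquad w_{10^l/2}(S,E_l) \le 1,
$$
taking $E_l = \{0\}$ when $d_l^{1/2} \ge n$. We define increasing subspaces $H_l$, starting
with $H_l = \{0\}$ for $l \le 0$. In this section $P_l$ denotes the projection onto $H_l$, and
$Q_l = P_l-P_{l-1}$. For $l \ge 0$, let $H_{l+1}$ be spanned by $H_l$, $E_{l+1}^\perp$,
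$D(Q_l)H_l$, and the eigenvectors of $D(P_l)$ with eigenvalues larger than $d_l^{-3}$. If
$\dim H_l \le d_l$, then by \eqref{D},
$$
\dim H_{l+1} \le d_l+d_l^5+d_l+d_l^4 \le d_{l+1}.
$$
So $\dim H_l \le d_l$ for all $l$, and $H_l = \R^n$ for large $l$.

For a matrix $A$, put $\TT(A) = \sum_lQ_lAP_{l-2}$. The matrix $A-\TT(A)-\TT(A^T)^T$ is block
tridiagonal. Therefore
\begin{equation} \label{blocks}
\|A\| \le 3\max_{|l-l'| \le 1}\|Q_lAQ_{l'}\|+\|\TT(A)\|+\|\TT(A^T)\|.
\end{equation}

\smallskip
{\bf Step 2: the blocks near the diagonal.}
For $l \ge 1$ let $B_l = (Q_l+Q_{l+1})S(Q_l+Q_{l+1})$. This is a sum of independent symmetric
matrices of rank at most one, acting on a space of dimension at most $d_{l+1}$. Its parameter
\eqref{S V} does not exceed $V$. For $l \ge 2$, the space on which it acts is contained in
$E_{l-1}$. For $l=1$ we use instead that $w_2(S,\R^n) \le \|V\|_{L_2} \le 1$. In both cases,
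Lemma~\ref{scalar} bounds the weak moments of $B_l$ of order $p = 10^{l+1}$ by an absolute
constant. By Corollary~\ref{restricted} and Markov's inequality,
$$
\P\{\|B_l\|>C,\ V \le 10\} \le 1/d_{l+1}.
$$
Since $\P\{V>10\} \le 0.005$, the union bound gives
\begin{equation} \label{near}
\P\Big\{ \max_{|l-l'| \le 1}\|Q_lSQ_{l'}\|>C \Big\} \le 0.01.
\end{equation}

\smallskip
{\bf Step 3: the blocks far from the diagonal.}
Put
$$
\Gamma_i = \sum_l\tr(Q_l\Theta_i)\,P_{l-2}\Theta_iP_{l-2}, \qquad
\tau = \E\Big\|\sum_i\Gamma_i\Big\|.
$$
Let each of $\xi_i,\eta_i$ stand for one of the vectors $X_i,Y_i$, and let $c_{il} \in [0,1]$
be functions of $(X_i,Y_i)$. We claim that the matrices
$T_i = \sum_lc_{il}Q_l\xi_i\eta_i^TP_{l-2}$ satisfy
\begin{equation} \label{far}
\E\Big\|\sum_i\e_iT_i\Big\|^2 \le \tau+1.
\end{equation}
To see this, write
$$
\Big(\sum_i\e_iT_i\Big)^T\Big(\sum_i\e_iT_i\Big) = \sum_iT_i^TT_i+\sum_{l \ge 3}O_l,
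$$
where
$$
O_l = \sum_{i \ne j}\e_i\e_jc_{il}c_{jl}\ip{Q_l\xi_i}{\xi_j}\,P_{l-2}\eta_i\eta_j^TP_{l-2}.
$$
We have $T_i^TT_i \preceq \Gamma_i$. Averaging first over the signs and then using
independence, we also have
\begin{align*}
\E\|O_l\|_{\HS}^2
&\le 2\sum_{i \ne j}\E\ip{Q_l\xi_i}{\xi_j}^2\|P_{l-2}\eta_i\|_2^2\|P_{l-2}\eta_j\|_2^2 \\
&\le 2\tr\big(Q_lD(P_{l-2})Q_l\big)^2 \le 2d_{l-2}^{-2}.
\end{align*}
In the last step we used that $Q_lD(P_{l-2})Q_l$ has trace at most $d_{l-2}$ and, by the
choice of $H_{l-1}$, norm at most $d_{l-2}^{-3}$. Thus $\sum_l\E\|O_l\| \le 1$, and \eqref{far}
follows.

\smallskip
{\bf Step 4: control of $\tau$.}
Write $D_l = D(Q_l)$, so that $\sum_lD_l \preceq I$ and
$\sum_i\E\Gamma_i = \sum_lP_{l-2}D_lP_{l-2}$. Given a unit vector $v$, let
$v_l = (Q_{l-1}+Q_l+Q_{l+1})v$. Then $v-v_l = P_{l-2}v+(I-P_{l+1})v$. These two terms are
orthogonal with respect to the quadratic form of $D_l$, because $D_lH_l \subseteq H_{l+1}$.
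Hence
$$
\ip{D_lP_{l-2}v}{P_{l-2}v} \le \ip{D_l(v-v_l)}{v-v_l} \le 2\ip{D_lv}{v}+2\|v_l\|_2^2.
$$
Summing over $l$ gives $\|\sum_i\E\Gamma_i\| \le 8$. By symmetrization,
$\tau \le 8+2\E\|\Gamma\|$, where $\Gamma = \sum_i\e_i\Gamma_i$.

Now take $c_{il} = \tr((I-P_{l+1})\Theta_i) \le \tr\Theta_i \le 1$. By the definition of
$\Gamma_i$,
$$
Q_l\Gamma_iQ_{l'} = c_{il}\,Q_l\Theta_iQ_{l'} \quad \text{for } l' \le l.
$$
So every block of $\Gamma$ has norm at most $\|U\|$, and $\TT(\Gamma)$ is the sum of two
matrices of the kind estimated in \eqref{far}. By \eqref{blocks},
$\E\|\Gamma\| \le 3+4\sqrt{\tau+1}$. As $\tau$ is finite, we conclude that $\tau \le C$.

Finally, \eqref{far} with $c_{il}=1$ shows that $\E\|\TT(S)\|+\E\|\TT(S^T)\| \le C$. Combining
this with \eqref{blocks} and \eqref{near} gives $\P\{\|S\|>C\} \le 1/24$. Lemma~\ref{HJ} yields
$\E\|S\| \le C$.
\end{proof}

\begin{proof}[Proof of the lower bound]
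By \eqref{V lower} and Lemma~\ref{HJ}, $\|V\|_{L_2} \lesssim M+\E\|S\|$. So we can rescale to
have $M \le 1/2$, $\E V^2 \le 1/2$ and $\E\|S\| \le 1$, and we must show that $w(S) \le C$.

Assume that $w(S)>C_3$, where $C_3$ is a large constant. Then there is $p \ge 2$ such that
$w_p(S,E)>C_3$ whenever $\codim E \le e^p$. By Lemma~\ref{scalar}, $w_p(S,\R^n) \le 10p$. So we
can make $p$ as large as we wish by the choice of $C_3$. Let $k = \lfloor e^{p/4}\rfloor$.

\smallskip
{\bf Step 1: selection of directions.}
We successively choose pairs of unit vectors $u_l,v_l$, $l = 1,\ldots,k$, with
$\|\ip{Su_l}{v_l}\|_{L_p}>C_3$. Let $\Pi_l$ be the projection onto their span. We require
$u_l$ and $v_l$ to be orthogonal to all eigenvectors of $D(\Pi_{l'})$, $l'<l$, with
eigenvalues larger than $1/(2k^2)$. By \eqref{D}, this defines a subspace of codimension at
most $4k^3 \le e^p$, so the choice is possible. The variables $a_{il} = \ip{Z_iu_l}{v_l}$
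satisfy $|a_{il}| \le \tr(\Pi_l\Theta_i)$. Hence
\begin{equation} \label{overlap}
\sum_i\E|a_{il}a_{il'}| \le \tr\big(\Pi_lD(\Pi_{l'})\big) \le k^{-2} \quad \text{for } l'<l.
\end{equation}

\smallskip
{\bf Step 2: making the supports disjoint.}
Let $\xi_{il} = a_{il}$ if $l$ is the first index that maximizes $|a_{il}|$, and let
$\xi_{il}=0$ otherwise. Write $\ip{Su_l}{v_l} = S_l+\eta_l$, where $S_l = \sum_i\xi_{il}$. Both
$S_l$ and $\eta_l$ are sums of independent symmetric variables bounded by $1$. By
\eqref{overlap},
$$
\E\eta_l^2 \le \sum_{l' \ne l}\sum_i\E|a_{il}a_{il'}| \le 1/k.
$$
So $\E\max_l|\eta_l| \le 1$, and therefore
\begin{equation} \label{max Sl}
\E\max_l|S_l| \le 2.
\end{equation}
The inequality $\cosh(\theta x) \le 1+x^2e^\theta$ for $|x| \le 1$ shows that
$\E e^{\theta\eta_l} \le e$ when $\theta = \log k$. By \eqref{mgf}, $\|\eta_l\|_{L_p} \le C$.
Thus $\|S_l\|_{L_p} \ge C_3-C$.

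\smallskip
{\bf Step 3: the second moment method.}
Let $r$ be an even integer between $cp$ and $2cp$, where $c$ is small. If $C_3$ is large
enough in terms of $c$, then Lemma~\ref{scalar} implies $\|S_l\|_{L_r} \ge 10$. A second
application of that lemma gives
$$
\E S_l^{2r} \le 40^{2r}(\E S_l^r)^2 \le \frac k8(\E S_l^r)^2.
$$
For $l \ne l'$ we have $\E S_l^rS_{l'}^r \le \E S_l^r\,\E S_{l'}^r$. Indeed, expand both sides
into monomials. All moments of the $\xi_{il}$ are nonnegative. A monomial that contains both
$\xi_{il}$ and $\xi_{il'}$ for some $i$ vanishes on the left, and every other monomial
contributes equally to the two sides.

It follows that $k^{-1}\sum_lS_l^r/\E S_l^r$ has mean $1$ and variance at most $1/8$. With
probability at least $1/2$ it is at least $1/2$, and then $\max_l|S_l| \ge 10/\sqrt2$. This
contradicts \eqref{max Sl}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{rank one}(i)]
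By the choice of $M$, the event $\max_{j \ne i}\|Z_j\| \le M$ has probability at least $1/2$.
It is independent of $Z_i$, so
$$
\E\|S-\bar S\|
\le 2\sum_i\E\|Z_i\|\one_{\{\|Z_i\|>M \ge \max_{j \ne i}\|Z_j\|\}} \le M.
$$
By symmetry, $\E\|\bar S\| \le \E\|S\|$ and $M \le 2\E\|S\|$. Let $\bar V$ be the parameter
\eqref{S V} of $\bar S$. Theorem~\ref{bounded sums} now gives
\begin{equation} \label{truncated}
\E\|S\| \asymp M+\E\|\bar S\| \asymp M+\|\bar V\|_{L_2}+w(\bar S).
\end{equation}
Note that $\bar V$ is the norm of the block row formed by the truncated summands and their
transposes. This row is a sum of independent symmetric matrices of norm at most $\sqrt2M$.
By Lemma~\ref{HJ}, $M+\|\bar V\|_{L_2} \lesssim M+\E\bar V \lesssim \E V$. Conversely,
$\E V \lesssim \E\|S\|$ by \eqref{V lower} and the Khintchine--Kahane inequality. These two
bounds and \eqref{truncated} prove the claim.
\end{proof}

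\section{Sample covariance matrices} \label{s: covariance}

We apply the preceding results to $S = \sum_{i \le N}\e_iX_iX_i^T$. Since $S$ is self-adjoint,
polarization allows us to take $u=v$ in the definition of its weak moments.

\begin{proof}[Proof of Theorem~\ref{main}]
By symmetrization,
$$
\tfrac12N\,\E\|\Sigma_N-\Sigma\| \le \E\|S\| \le 2N\,\E\|\Sigma_N-\Sigma\|+\sqrt N\|\Sigma\|.
$$
By Jensen's inequality, $\E\|S\| \ge \|\Sigma\|\,\E|\sum_i\e_i| \gtrsim \sqrt N\|\Sigma\|$. So
the left side in the theorem is equivalent to $N^{-1}\E\|S\|$.

Let $\sigma^2 = N\|\E\|\bar X\|_2^2\bar X\bar X^T\|$. In the notation of \eqref{truncated}, we
have $\bar V^2 = 2\|\sum_i\|\bar X_i\|_2^2\bar X_i\bar X_i^T\|$. Jensen's inequality,
symmetrization and the contraction principle give
$$
2\sigma^2 \le \E\bar V^2 \le 2\sigma^2+4M\,\E\|S\|.
$$
Substituting this into \eqref{truncated}, we get
$$
M+\sigma+w(\bar S) \lesssim \E\|S\| \lesssim M+\sigma+w(\bar S)+\sqrt{M\,\E\|S\|}.
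$$
Hence $\E\|S\| \asymp M+\sigma+w(\bar S)$, and it remains to divide by $N$.
\end{proof}

Let us justify Remark~3 after Theorem~\ref{main}. If $\Sigma=I$ and $\Pi$ is a projection of
rank two, then $\|\Pi(X_iX_i^T-I)\Pi\|_{\HS} \ge 1$. So symmetrization and the
Khintchine--Kahane inequality give $\E\|\Sigma_N-I\| \gtrsim N^{-1/2}$.

\begin{proof}[Proof of Theorem~\ref{sample size}]
(i) Fix $p \ge 2$, and take a subspace $E$ of codimension at most $e^p$ on which \eqref{kappa}
holds with $2\kappa$. Let $x \in E \cap S^{n-1}$, and put $\xi = \ip Xx^2$ and
$$
\theta_0 = \frac{p}{2\kappa n}, \qquad \theta = \frac{p}{2\sqrt{\kappa nN}} \le \theta_0.
$$
Comparing power series, we get
$$
\E\cosh(\theta\xi)-1 \le \frac{\theta^2}{\theta_0^2}\,\E\big(\theta_0\xi e^{\theta_0\xi}\big)
\le \frac{2\theta^2}{\theta_0} = \frac pN.
$$
Thus $\E e^{\theta|\ip{Sx}{x}|} \le 2e^p$, and \eqref{mgf} shows that
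$w(S) \lesssim \sqrt{\kappa nN}$. Truncation does not increase the weak moments. In
Theorem~\ref{main} we also have $M \le 2K^2n$ and
$\|\E\|\bar X\|_2^2\bar X\bar X^T\| \le K^2n$. Therefore
$$
\E\|\Sigma_N-\Sigma\| \lesssim \frac{K^2n}{N}+K\sqrt{\frac nN}+\sqrt{\frac{\kappa n}{N}}
\lesssim K\sqrt{\frac{\kappa n}{N}}.
$$

(ii) By assumption, $\|S\| \le N\|\Sigma_N\| \le 2N$ with probability at least $0.99$. Each
summand has norm at most $K^2n \le K^2N$. By Lemma~\ref{HJ} and Theorem~\ref{bounded sums},
$w(S)<R$, where $R = CK^2N$ with $C \ge 1$.

Fix $p$ with $2 \le p<\log n$, and choose a subspace $E$ of codimension at most $e^p$ with
$w_p(S,E) \le R$. Let $x \in E \cap S^{n-1}$, $\xi = \ip Xx^2$ and $\theta = p/(10R)$.
Lemma~\ref{scalar} gives $(\E\cosh\theta\xi)^N \le e^p$. As $p \le N$, it follows that
$\E\cosh(\theta\xi)-1 \le 2p/N$. For $t \ge 0$ and $0<\delta \le 1/2$ one has
$t(e^{\delta t}-1) \le \delta t^2e^{t/2} \le C\delta(\cosh t-1)$. Hence
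$$
\E\,\xi e^{\delta\theta\xi} \le \E\xi+\frac{C\delta}{\theta}\cdot\frac{2p}{N}
\le 1+C\delta K^2.
$$
The right side is at most $2$ if $\delta = cK^{-2}$, and then $\delta\theta$ is a constant
multiple of $p/(K^4N)$. So \eqref{kappa} holds with $\kappa = CK^4N/n$. This shows that
$\kappa(X) \lesssim K^4N/n$, as claimed.
\end{proof}

\end{document}
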